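\documentclass{amsproc}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\esf}{\mathbb{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\su}{\mathrm{SU}(2)}
\newcommand{\ve}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Elliptic Weingarten spheres in homogeneous three-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every homogeneous three-sphere, every elliptic Weingarten
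equation is satisfied by at most one immersed sphere up to ambient isometry.
This sphere exists for all uniformly elliptic equations and for every positive
constant value of the extrinsic curvature. We also prove existence and
uniqueness of spheres of constant anisotropic mean curvature for every left
invariant elliptic integrand.
\end{abstract}
\maketitle

\section{Introduction.}

The Hopf problem for a curvature equation in a three-manifold asks for all the
immersed spheres that solve it. Its classical setting is that of the
\emph{elliptic Weingarten equations}
\begin{equation}\label{wein}
H=\varphi(H^2-K_e),\qquad \varphi\in C^\infty([0,\infty)),\qquad
4t\,\varphi'(t)^2<1,
\end{equation}
where $H$ and $K_e$ are the mean and the product of the principal curvatures.
A smooth, oriented, immersed sphere satisfying \eqref{wein} will be called a
\emph{$\varphi$-sphere}. Constant mean curvature corresponds to constant
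$\varphi$, and constant extrinsic curvature $K_e=c>0$ to
$\varphi(t)=\sqrt{c+t}$. In space forms all $\varphi$-spheres are round
(see \cite{Ho,GM2}). For homogeneous three-spheres of non-constant curvature,
the two main known results are the following.

\begin{theorem}[Meeks-Mira-P\'erez-Ros \cite{MMPR1}]\label{mmpr}
A compact, simply connected homogeneous three-manifold contains, for each
$H\in\R$, exactly one sphere of constant mean curvature $H$ up to isometry.
This sphere has a center of symmetry, is Alexandrov embedded, has index one and
nullity three, and depends analytically on $H$.
\end{theorem}

\begin{theorem}[G\'alvez-Mira \cite{GM2}]\label{gm}
In a Berger sphere, every $\varphi$-sphere is rotational, provided that the
inextendible rotational solution of \eqref{wein} which meets its axis
orthogonally has bounded second fundamental form. This is the case if $\varphi$
lies between two positive constants or if $\varphi(t)=\sqrt{c+t}$.
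\end{theorem}

Both theorems have versions in non-compact spaces \cite{MMPR2,GM2}. The first
is limited to constant mean curvature, and the second to spaces with a
one-parameter group of rotations. In this paper we remove both limitations in
the compact case.

\begin{theorem}\label{main}
Let $X$ be a compact, simply connected homogeneous three-manifold and let
$\varphi$ be as in \eqref{wein}. Then:
\begin{enumerate}[(1)]
\item\label{exist} There is a $\varphi$-sphere in $X$ if
$\varphi(t)=\sqrt{c+t}$ with $c>0$, or if
\begin{equation}\label{growth}
\lim_{t\to\infty}\big(\sqrt t-|\varphi(t)|\big)=\infty .
\end{equation}
\item\label{uniq} For every $\varphi$, any two $\varphi$-spheres in $X$ differ
by an ambient isometry.
\item\label{center} Every $\varphi$-sphere has a center of symmetry: a point
such that all the isometries of $X$ fixing it preserve the sphere.
\item\label{alex} If $\varphi>0$, every $\varphi$-sphere is Alexandrov embedded,
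i.e., it extends to an immersion of a closed three-ball into which its unit
normal points. If $\varphi=0$, it is embedded.
\item\label{null} The left invariant Gauss map of every $\varphi$-sphere is a
diffeomorphism, and the linearization of \eqref{wein} on it has nullity three.
If $\varphi$ is constant, the index is one.
\end{enumerate}
Moreover, if \eqref{growth} holds, there is a smooth family
$\{S(h)\mid h\in\R\}$ of $(\varphi+h)$-spheres with a common center of symmetry,
and this family is analytic if $\varphi$ is.
\end{theorem}

Theorem~\ref{mmpr} is the case of constant $\varphi$ (for $H<0$, reverse the
orientation), and it is not used in our proof. Condition \eqref{growth} says that
the curve defined by \eqref{wein} in the plane of principal curvatures has no
horizontal or vertical asymptote. It holds if $\varphi$ is bounded, and if
\eqref{wein} is uniformly elliptic, that is, $\sup 4t\varphi'(t)^2<1$. We do not
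decide existence for the functions $\varphi$ not covered by item~(\ref{exist}),
but the other four items need no growth condition. In particular,
\emph{every elliptic Weingarten sphere in a Berger sphere is rotational}, which
answers Problem~(P) of \cite{GM2} for these spaces. Items~(\ref{exist}) and
(\ref{uniq}) also classify the spheres of constant positive extrinsic curvature
in every $X$. In item~(\ref{alex}) one cannot ask for embeddedness, even for
constant $H$ or $K_e$ \cite{To,GM2}.

Recall that $X$ is isometric to $\su$ with a left invariant metric, and that
the left invariant Gauss map $G$ of a surface is obtained by left translating
its unit normal to the unit sphere $\esf^2$ of the Lie algebra. Our second
extension of Theorem~\ref{mmpr} assumes no symmetry other than left invariance.
A function $\psi\in C^\infty(\esf^2)$ is an \emph{elliptic integrand} if
$\nabla^2\psi+\psi I$ is positive definite. A surface has \emph{constant
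anisotropic mean curvature} $h$ if the first variation of $\int\psi(G)$ is
$-2h\int u$ for every compactly supported normal speed $u$.

\begin{theorem}\label{aniso}
For every elliptic integrand $\psi$ and every $h\in\R$, there is an immersed
sphere of constant anisotropic mean curvature $h$ in $X$, and it is unique up to
left translations. Its Gauss map is a diffeomorphism, and it has index one and
nullity three. If $\psi$ is even, it is Alexandrov embedded for $h>0$ and
embedded for $h=0$.
\end{theorem}

In $\R^3$ the corresponding uniqueness statement is due to He and Li \cite{HL}
and to Koiso and Palmer \cite{KP}; there the solution is explicit, namely the
Wulff shape. For min-max existence results in general closed three-manifolds,
see \cite{DD,DHW}.

Both theorems come from a result on general left invariant elliptic equations,
Theorem~\ref{general}. We use the deformation scheme of Daniel and Mira \cite{DM}
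and of \cite{MMPR1}, and we take from \cite{MMPR1} the idea of studying limit
surfaces invariant under a Killing field. Uniqueness is reduced, by a theorem of
G\'alvez and Mira \cite{GM1}, to finding one solution whose Gauss map is a
diffeomorphism. Recently G\'alvez, Lian and Zhang \cite{GLZ} solved the Minkowski
problem in the round three-sphere along these lines, with estimates specific to
the Gauss curvature equation, and our openness argument is close to theirs. The
use of a symmetry group to remove the cokernel of the linearization goes back, in
Euclidean space, to Guan and Guan \cite{GG}. In \cite{MMPR1}, the control of the
Gauss map and the area estimate rest on the index and on the stability theory of
the self-adjoint Jacobi operator. The linearization of \eqref{wein} is in general
not self-adjoint. Our main new tool is a compactness theorem,
Theorem~\ref{compact}, that uses only ellipticity and left invariance.

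The proof runs as follows. We write all equations in the round metric. Then the
Jacobian of the Gauss map is the Gaussian curvature $K$, and we deform spheres
with $K>0$. Under \eqref{growth}, the inequality $K>0$ bounds the second
fundamental form pointwise, so the problem is to bound $K$ from below. If the
minimum of $K$ tends to zero, the spheres converge near their minimum points to a
flat invariant surface. After division by that minimum, one component of the
\emph{right} invariant Gauss map converges to a solution of the linearized
equation. Injectivity of the Gauss map forces this solution to be defined on a
cylinder and to tend to $+\infty$ and $-\infty$ at the two ends, which we rule out
by the maximum principle. Uniqueness without \eqref{growth} follows by changing
the equation where the curvature is large. Existence for constant $K_e$ needs
one more estimate, which is proved in Section~\ref{sec:Ke}.

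\section{Background material on left invariant curvature equations.}
\label{sec:back}

\subsection{The two Gauss maps.}
We identify $\su$ with the unit quaternions $\esf^3$, and its Lie algebra with the
imaginary quaternions $\R^3$. We write $R_q(x)=qxq^{-1}$ for the rotation of
$\R^3$ given by $q\in\esf^3$. The symbols $H,K_e$ refer to the metric of $X$.
\emph{All other metric notions refer to the round metric of $\esf^3$}, unless we
say otherwise. Surfaces are smooth and connected.

Let $f\colon\Sigma\to\esf^3$ be an immersion with unit normal $N$. Its left and
right invariant Gauss maps are
\[
\nu=f^{-1}N,\qquad \mu=Nf^{-1},
\]
both with values in $\esf^2\subset\R^3$. The map $G$ of the Introduction is
the composition of $\nu$ with a fixed diffeomorphism. We identify $T_p\Sigma$ with
$\nu(p)^\perp$ by means of $f^{-1}df$, orient it by the rotation
$J=\nu\times\cdot\,$, and denote the area form by $dS$. The shape operator $A$,
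given by $dN=-df\circ A$, becomes a symmetric endomorphism of $\nu^\perp$, and the
Gaussian curvature is $K=1+\det A$. Since $\nu v=-v\nu=Jv$ for $v\perp\nu$,
differentiation gives the classical formulas (cf.\ \cite[Lemma~2.1]{GLZ})
\begin{equation}\label{dgauss}
d\nu=J-A,\qquad d\mu=-R_f\circ(J+A).
\end{equation}
Thus $d\mu$ never vanishes, and both Gauss maps have Jacobian $K$. On a sphere
with $K>0$ both are diffeomorphisms. Such a sphere has a unique \emph{Gauss
parametrization} $f\colon\esf^2\to\esf^3$, for which $\nu$ is the identity.

\subsection{Left invariant equations.}
Let $\cJ$ be the bundle of pairs $(\nu,A)$, where $\nu\in\esf^2$ and $A$ is a
symmetric endomorphism of $\nu^\perp$. Given $F\in C^\infty(\cJ)$, an
\emph{$F$-surface} is an oriented immersed surface on which $F(\nu,A)=0$. Left
translations do not change $(\nu,A)$, and reversing the orientation changes it
to $(-\nu,-A)$.

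\begin{definition}\label{defF}
We call $F$ \emph{elliptic} if its gradient $\partial_AF$ along the fibers is
everywhere positive definite. An elliptic $F$ is \emph{coercive} if there is
$\lambda>0$ such that
\[
F(\nu,-\lambda\Pi)<0<F(\nu,\lambda\Pi)
\]
for all $\nu$ and all orthogonal projections $\Pi$ of $\nu^\perp$ of rank one.
A \emph{balanced class} is one of the following convex sets of elliptic
functions:
\begin{enumerate}[(a)]
\item The set $\cB_\Gamma$ of those with $F(R\nu,RAR^{-1})=F(\nu,A)$ for all
$R\in\Gamma$. Here $\Gamma$ is a closed subgroup of $\mathrm{SO}(3)$ that fixes
no non-zero vector.
\item The set $\cB_0$ of those with $\int F(\nu,A)\,\mu\,dS=0$ on every immersed
sphere.
\end{enumerate}
\end{definition}

\begin{lemma}\label{curv}
Let $F_0,F_1$ be elliptic and coercive. The set of $(\nu,A)$ with $\det A\geq-1$
at which some convex combination of $F_0$ and $F_1$ vanishes is compact.
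\end{lemma}
\begin{proof}
By monotonicity, one $\lambda$ serves for both functions. Choose $\ve>0$ with
$F_i(\nu,\lambda\Pi-\ve(I-\Pi))>0$ for all $i,\nu,\Pi$. If the larger eigenvalue
of $A$ exceeds $\max\{\lambda,1/\ve\}$, then the other is at least $-\ve$, so both
$F_i(\nu,A)$ are positive. The lower bound for the eigenvalues is obtained in the
same way.
\end{proof}

\subsection{Weingarten equations.}\label{sub:wein}
Let $g$ be the left invariant metric of $X$, and let $\Gamma_X$ be the group of
rotations of $\R^3$ that preserve $g$ at the identity. Diagonalizing $g$, we see
that $\Gamma_X$ contains the half-turns about three orthogonal axes, so it fixes
no non-zero vector. If $X$ does not have constant curvature, the isometries of
$X$ fixing the identity are exactly the maps $y\mapsto qyq^{-1}$ with
$R_q\in\Gamma_X$; see \cite[Section~6]{MMPR1}.

The Levi-Civita connections of $g$ and of the round metric differ by a left
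invariant symmetric tensor. Hence the second fundamental form in $X$ is
\begin{equation}\label{IIg}
II_X=\varrho(\nu)\,\langle(A+C(\nu))\,\cdot\,,\cdot\,\rangle,
\end{equation}
where $\varrho>0$ and the symmetric endomorphism $C$ depend smoothly on $\nu$ and
$g$. So
\[
F_\varphi=H-\varphi(H^2-K_e)
\]
is a smooth $\Gamma_X$-invariant function on $\cJ$. Let $\kappa_1\geq\kappa_2$ be
the principal curvatures in $X$ and $t=H^2-K_e=(\kappa_1-\kappa_2)^2/4$. The
gradient of $F_\varphi$ with respect to $II_X$ has eigenvalues
$\frac12\pm\sqrt t\,\varphi'(t)>0$. Therefore $F_\varphi\in\cB_{\Gamma_X}$.

If \eqref{growth} holds, then $F_\varphi$ is coercive. Indeed, for $A=\lambda\Pi$
and $\lambda\to\infty$, formula \eqref{IIg} shows that $\kappa_2$ stays bounded
and $t\to\infty$, uniformly in $\nu$ and $\Pi$. Thus
$F_\varphi=\kappa_2+\sqrt t-\varphi(t)\to\infty$. Likewise
$F_\varphi=\kappa_1-\sqrt t-\varphi(t)\to-\infty$ for $A=-\lambda\Pi$.

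\subsection{Anisotropic mean curvature.}\label{sub:aniso}
In local coordinates, the functional $\int\psi(G)$ in $X$ is
$\int\Psi(f^{-1}f_x\wedge f^{-1}f_y)\,dx\,dy$, with $\Psi$ positively homogeneous
of degree one on $\Lambda^2\R^3$. Ellipticity means that the Hessian of $\Psi$ is
positive semidefinite of rank two, which does not involve the metric. Also, left
invariant volume forms are proportional. After multiplying $h$ by a positive
constant, we may thus assume in Theorem~\ref{aniso} that the metric is round.

Put $W=\nabla^2\psi+\psi I$. Under a variation with velocity $uN$, the derivatives
of $\nu$ and $dS$ are $-\nabla u$ and $-u\tr A\,dS$. By \eqref{dgauss}, the
tangent field $f\,\nabla\psi(\nu)$ has divergence
$\tr(\nabla^2\psi\,(J-A))=-\tr(\nabla^2\psi\,A)$. Integrating by parts, the first
variation of $\int\psi(\nu)\,dS$ is $-\int\tr(WA)\,u\,dS$. So the equation of
Theorem~\ref{aniso} is $F_{\psi,h}=0$, where
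\[
F_{\psi,h}(\nu,A)=\tr(W(\nu)A)-2h .
\]
This function is elliptic and coercive. For $a\in\R^3$, the left translations
$e^{ta}f$ have normal speed $\langle af,N\rangle=\langle a,\mu\rangle$. They
preserve the functional, and the divergence-free field $y\mapsto ay$ has zero flux
through every closed surface in $\esf^3$. Hence $F_{\psi,h}\in\cB_0$. In
particular, $\tr A-2h$ belongs to every balanced class.

\section{The right invariant Gauss map of an $F$-surface.}\label{sec:gauss}

In this section $f\colon\Sigma\to\esf^3$ is an $F$-surface, and we assume only
that $\partial_AF$ is positive definite along it. For a small function $u$, let
$f_u=f\cos u+N\sin u$, and let $F[u]$ be the function $F(\nu,A)$ of $f_u$. The
\emph{linearized operator}
\[
\cL u=\frac{d}{d\ve}\Big|_{\ve=0}F[\ve u]
=\langle\partial_AF,\nabla^2u\rangle+\text{lower order terms}
\]
is elliptic and does not change under left translations of $f$. Since the
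$e^{ta}f$ are $F$-surfaces,
\begin{equation}\label{jacobi}
\cL\langle a,\mu\rangle=0\qquad\text{for all }a\in\R^3.
\end{equation}

Fix a positive orthonormal basis $e_1,e_2,e_3$ of $\R^3$. Where $\mu\neq\pm e_3$
we write
\begin{equation}\label{cyl}
\mu=\rho\,(\cos\theta\,e_1+\sin\theta\,e_2+w\,e_3),\qquad \rho=(1+w^2)^{-1/2}.
\end{equation}
The area form of $\esf^2$ is $d\theta\wedge d(\rho w)$, and so
\begin{equation}\label{jac}
K\,dS=\rho^3\,d\theta\wedge dw .
\end{equation}

\begin{lemma}\label{normal}
Let $s$ be a function such that $(\theta,s)$ are local coordinates on $\Sigma$.
Then $\cL(\rho v)=\alpha\,(Pv+v)$ for all $v$, where $\alpha>0$ and
\[
P=\partial_\theta^2+2\beta\,\partial_\theta\partial_s+\gamma\,\partial_s^2
+\delta\,\partial_s,\qquad \gamma>\beta^2 .
\]
The functions $w$ and $k=w_s$ satisfy
\begin{align}
w_{\theta\theta}+w+2\beta k_\theta+\gamma k_s+\delta k&=0,\label{eqw}\\
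k_{\theta\theta}+k+(2\beta k_\theta+\gamma k_s+\delta k)_s&=0.\label{eqk}
\end{align}
\end{lemma}
\begin{proof}
By ellipticity, $\cL(\rho v)=\alpha(Pv+b_1v_\theta+b_0v)$ with $\alpha,P$ as
stated. By \eqref{jacobi} this vanishes for $v=\cos\theta$ and $v=\sin\theta$,
which gives $b_1=0$ and $b_0=1$. It also vanishes for $v=w$, which is \eqref{eqw}.
Differentiating in $s$ gives \eqref{eqk}.
\end{proof}

The next lemma is a version of Lewy's theorem on Jacobians \cite{Le}.

\begin{lemma}\label{lewy}
If $K\geq0$ on $\Sigma$ and $K$ vanishes at some point, then $K=0$ everywhere and
$\mu(\Sigma)$ lies in a great circle.
\end{lemma}
\begin{proof}
Let $K(p)=0$. As $d\mu_p\neq0$, we can take $e_1=\mu(p)$ and $e_2$ in the image of
$d\mu_p$. Then $d\theta_p\neq0$, and there is a positive chart $(\theta,s)$ around
$p$. By \eqref{jac}, $k\geq0$ and $k(p)=0$. The strong maximum principle for
\eqref{eqk} gives $k=0$ near $p$. Thus the zero set of $K$ is open, and so it is
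all of $\Sigma$. Near $p$, \eqref{eqw} shows that $w$ is a linear combination of
$\cos\theta$ and $\sin\theta$. So $\mu$ maps small open sets onto arcs of great
circles, and by connectedness these circles coincide.
\end{proof}

\section{Spheres of positive curvature.}\label{sec:pos}

\begin{theorem}\label{pos}
Let $F$ be elliptic and let $f\colon\esf^2\to\esf^3$ be the Gauss parametrization
of an $F$-sphere with $K>0$. Then:
\begin{enumerate}[(1)]
\item Every $F$-sphere is a left translation of $f$.
\item $\ker\cL=\{\langle a,\mu\rangle\mid a\in\R^3\}$, which has dimension three.
\item If $F\in\cB_\Gamma$, there is a point $o\in\esf^3$, unique up to sign, such
that
\[
o^{-1}f(R_qx)=q\,\big(o^{-1}f(x)\big)\,q^{-1}\qquad
\text{whenever }R_q\in\Gamma,\ x\in\esf^2 .
\]
\item If $F_\tau$ is a smooth family in a balanced class and $F_{\tau_0}=F$, then
$f$ lies in a smooth family of $F_\tau$-spheres with $K>0$, defined for $\tau$
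near $\tau_0$. In the class $\cB_\Gamma$, the point $o$ can be kept fixed.
\end{enumerate}
\end{theorem}

\begin{proof}
{\bf Step 1:} \emph{Uniqueness.}
We use the following theorem of G\'alvez and Mira
\cite[Theorem~2.4 and Example~2.2]{GM1}. Suppose that a class of oriented surfaces
in a three-dimensional metric Lie group is defined, for graphs over each tangent
plane, by a smooth second order equation that is elliptic on a convex open set of
$2$-jets. If the class contains the left translations of a sphere whose left
invariant Gauss map is a diffeomorphism, then it contains no other immersed
sphere. For a graph in local coordinates, $A$ is an increasing affine function of
the Hessian. So the equation $F=0$ is elliptic at all $2$-jets, and item~(1)
follows.

\medskip
{\bf Step 2:} \emph{The kernel of $\cL$.}
This is the classical index argument of Alexandrov and Hopf; compare
\cite[Theorem~3.5]{GLZ}. In this step we identify the sphere with the unit sphere
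$\esf^2$ by means of $\mu$, and use the metric of the latter to define
$\sigma_u=\nabla^2u+u\langle\,,\rangle$. Linear functions have $\sigma_u=0$,
satisfy $\cL u=0$, and realize every $1$-jet at every point. Hence $\cL u$ is the
trace of $\sigma_u$ with respect to the Riemannian metric given by the principal
symbol of $\cL$.

Suppose that $\cL u=0$ and $u$ is not linear. Away from the zeros of $\sigma_u$,
its positive eigendirection for that metric is a line field. At a zero $p$,
subtract from $u$ the linear function with the same $1$-jet. By strong unique
continuation, the difference vanishes at $p$ to a finite order $m\geq3$. In
coordinates that are orthonormal at $p$, its leading term is a harmonic
homogeneous polynomial $U$, and $\sigma_u=D^2U+O(|x|^{m-1})$. So the zero is
isolated and the line field has index $-(m-2)/2<0$ there. This contradicts the
Poincar\'e-Hopf theorem.

\medskip
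{\bf Step 3:} \emph{The center of symmetry.}
Let $\wt\Gamma=\{q\in\esf^3\mid R_q\in\Gamma\}$. For $q\in\wt\Gamma$, the sphere
$fq^{-1}$ has data $(R_q\nu,R_qAR_q^{-1})$, so it is an $F$-sphere. By Step~1 there
is a unique $\ell(q)\in\esf^3$ with
\[
f(R_qx)=\ell(q)\,f(x)\,q^{-1}\qquad\text{for all }x\in\esf^2 .
\]
This identity shows that $\ell\colon\wt\Gamma\to\su$ is a continuous homomorphism.
Taking for $x$ a fixed point of $R_q$, we get $\ell(q)=f(x)qf(x)^{-1}$. Thus $\ell$
and the inclusion are unitary representations of a compact group with the same
character. They are conjugate in $\mathrm U(2)$, hence in $\su$, so
$\ell(q)=oqo^{-1}$ for some $o\in\esf^3$. A quaternion that commutes with
$\wt\Gamma$ has its imaginary part fixed by $\Gamma$, and so it is real. Therefore
$o$ is unique up to sign.

\medskip
{\bf Step 4:} \emph{Deformation.}
First let the class be $\cB_\Gamma$. After a left translation, $o=1$. Then
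$u\mapsto F_\tau[u]$ sends small $\Gamma$-invariant $C^{2,\alpha}$ functions to
$\Gamma$-invariant $C^{\alpha}$ functions. Between these spaces $\cL$ has Fredholm
index zero, because $\cL-m$ is invertible for large constants $m$ and commutes
with $\Gamma$. Since $\mu\circ R=R\circ\mu$ for $R\in\Gamma$, the function
$\langle a,\mu\rangle$ is invariant only if $a=0$. By Step~2, $\cL$ is an
isomorphism between the invariant spaces, and the implicit function theorem gives
invariant solutions $u_\tau$ of $F_\tau[u]=0$.

Now let the class be $\cB_0$, and write $\mu_u,dS_u$ for the data of $f_u$.
Differentiating $\int F[u]\mu_u\,dS_u=0$ at $u=0$ gives $\int(\cL u)\mu\,dS=0$.
Since $\cL$ has Fredholm index zero, Step~2 shows that its image is
$(\ker\cL)^\perp$. By the implicit function theorem, the equation
\[
F_\tau[u]=\langle a,\mu_u\rangle
\]
has a family of small solutions $(u_\tau,a_\tau)\in(\ker\cL)^\perp\times\R^3$, and
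they are smooth by elliptic regularity. As $F_\tau\in\cB_0$, they satisfy
$\int\langle a,\mu_u\rangle^2dS_u=0$. Since $\mu_u$ is onto, $a_\tau=0$.

In both cases the family is smooth by elliptic regularity, and the condition
$K>0$ is open.
\end{proof}

\section{Invariant limit surfaces of spheres of positive curvature.}
\label{sec:limits}

The next theorem assumes no balancing condition.

\begin{theorem}\label{compact}
Let $F_n\to F$ smoothly on compact subsets of $\cJ$, and let $\cD\subset\cJ$ be a
compact set on which $\partial_AF$ is positive definite. Let
$f_n\colon\Sigma_n\to\esf^3$ be $F_n$-spheres with $K_n>0$ whose data
$(\nu_n,A_n)$ lie in $\cD$. Then, after left translations and reparametrizations,
a subsequence converges smoothly to an $F$-sphere with $K>0$.
\end{theorem}

\begin{proof}
As $|A_n|$ is bounded, the surfaces are locally graphs over disks of a fixed
radius with uniform $C^2$ bounds. The first derivatives of the graphing functions
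satisfy uniformly elliptic linear equations with bounded coefficients and bounded
right-hand sides. Nirenberg's estimate in two variables
\cite[Theorem~12.4]{GT} gives uniform interior $C^{1,\alpha}$ bounds for these
derivatives, and Schauder theory gives bounds of all orders.

Let $K_n$ attain its minimum $\ve_n>0$ at $p_n$, and translate so that
$f_n(p_n)=1$. By the standard compactness theorem for pointed immersions, a
subsequence converges to a complete $F$-surface $f\colon\Sigma\to\esf^3$ with base
point $p$, with $K\geq0$ and data in $\cD$. This means that there are orientation
preserving \emph{embeddings} $\Psi_n$ of the domains of an exhaustion of $\Sigma$
into $\Sigma_n$, with $\Psi_n(p)=p_n$, such that $f_n\circ\Psi_n\to f$ smoothly on
compact sets. We use $\Psi_n$ to regard the data of $f_n$ as defined on these
domains. Note that $\mu_n$ is injective there.

If $K(p)>0$, then $K\geq K(p)$ everywhere. So $\Sigma$ is a sphere by Bonnet's
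theorem, and we are done. We assume from now on that $\ve_n\to0$, and reach a
contradiction in four steps.

\medskip
{\bf Step 1:} \emph{Global coordinates on the limit surface.}
By Lemma~\ref{lewy}, there is a positive orthonormal basis for which
$\mu=\cos\theta\,e_1+\sin\theta\,e_2$, with $\theta\colon\Sigma\to\R/2\pi\Z$ and
$\theta(p)=0$. As $\langle e_3f,N\rangle=0$, there is a unit vector field $T$ on
$\Sigma$ with $df(T)=e_3f$. Its flow $\phi_t$ is complete and satisfies
\begin{equation}\label{flow}
f\circ\phi_t=e^{te_3}f,\qquad \mu\circ\phi_t=e^{te_3}\mu\,e^{-te_3}.
\end{equation}
Hence $\phi_t$ preserves the metric and $\cL$, and $d\theta(T)=2$. Define $Y$ by
$d\theta(Y)=0$ and $dS(T/2,Y)=1$. This field is invariant under $\phi_t$. It is
complete, because $|Y|=|d\theta|$ is bounded by \eqref{dgauss}.

The flows of $T/2$ and $Y$ therefore define a transitive, locally free action of
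$\R^2$. Its orbit map at $p$ is a covering $\varpi\colon\R^2\to\Sigma=\R^2/\Lambda$,
with $\Lambda$ a discrete subgroup. The first coordinate of $\R^2$ is a lift of
$\theta$, and we call the second one $s$. Then $dS=d\theta\wedge ds$. In these
coordinates, the coefficients $\beta,\gamma,\delta$ of Lemma~\ref{normal} are
$\Lambda$-periodic and do not depend on $\theta$.

\medskip
{\bf Step 2:} \emph{There is a $\Lambda$-periodic function $\wh w$ on $\R^2$ with}
\begin{equation}\label{what}
P\wh w=-\wh w,\qquad \wh w_s\geq1,\qquad \wh w(0,0)=0 .
\end{equation}
Let $e^n_1=\mu_n(p)$, let $e^n_2$ be the unit vector in the direction of
$d\mu_n(T_p)$, and let $e^n_3=e^n_1\times e^n_2$. These bases converge to
$e_1,e_2,e_3$. Use them to define $\theta_n,w_n$ by \eqref{cyl}, and lift these
functions to larger and larger disks of $\R^2$, with $\theta_n(0,0)=0$. Then
$w_n\to0$ and $(\theta_n,s)$ converges to the identity, smoothly on compact sets.

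On any fixed disk we can therefore use $(\theta_n,s)$ as coordinates for large
$n$. The coefficients given by Lemma~\ref{normal} for $f_n$ converge smoothly to
$\beta,\gamma,\delta$. By the choice of basis, $w_n$ and $\partial_\theta w_n$
vanish at the origin. By \eqref{jac}, the function $k_n=\partial_sw_n$ equals
$(1+o(1))K_n$ uniformly on compact sets. Hence
\[
k_n/\ve_n\geq1-o(1)\ \text{ on compact sets},\qquad k_n(0,0)/\ve_n\to1 .
\]
The Harnack inequality and the Schauder estimates for \eqref{eqk} now bound
$k_n/\ve_n$ and all its derivatives on compact sets. On the line $s=0$, equation
\eqref{eqw} is an ordinary differential equation for $w_n/\ve_n$ with zero initial
data, whose inhomogeneous term is locally bounded with all its derivatives. Solving
it and then integrating $k_n/\ve_n$ in $s$, we bound $w_n/\ve_n$ and its
derivatives on compact sets.

A subsequence of $w_n/\ve_n$ thus converges to a function $\wh w$ satisfying
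\eqref{what}. Since the charts converge to the identity, the convergence also holds
in the fixed coordinates $(\theta,s)$. The $w_n$ are lifts of functions on domains
exhausting $\Sigma$, so $\wh w$ is $\Lambda$-periodic.

\medskip
{\bf Step 3:} \emph{$\Lambda$ contains a vector $(2\pi,s_0)$ with $s_0\neq0$.}
Since $\wh w_s\geq1$ on the whole plane, the function $\wh w(2\pi,\cdot)$ has a zero
$s_0$ and changes sign there. Hence there are points $x_n\to(2\pi,s_0)$ with
$\theta_n(x_n)=2\pi$ and $w_n(x_n)=0$. This says that
$\mu_n(\varpi(x_n))=e_1^n=\mu_n(p)$. By injectivity $\varpi(x_n)=p$, and so
$(2\pi,s_0)\in\Lambda$. By \eqref{flow}, $f(\varpi(2\pi,0))=e^{\pi e_3}f(p)=-f(p)$.
Therefore $s_0\neq0$.

\medskip
{\bf Step 4:} \emph{The contradiction.}
Both $P$ and $\wh w$ are defined on the cylinder $\R^2/\Z(2\pi,s_0)$, which has
$[0,2\pi]\times\R$ as a fundamental domain. On this domain $\wh w\to\pm\infty$
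uniformly as $s\to\pm\infty$. The functions $\beta,\gamma,\delta$ depend only on $s$
and have period $s_0$.

On $s_0$-periodic functions, the operator $\gamma\partial_s^2+\delta\partial_s$ has
Fredholm index zero. By the maximum principle, its kernel consists of the constants
and its image contains no non-zero constant. So there are an $s_0$-periodic function
$\chi$ and a number $b$ with $\gamma\chi''+\delta\chi'+\delta=b$. Then
\[
z=s-\frac{s_0}{2\pi}\,\theta+\chi(s)
\]
is well defined on the cylinder, $z-s$ is bounded on the fundamental domain, and
$Pz=b$. Moreover, $E:=z_\theta^2+2\beta z_\theta z_s+\gamma z_s^2\leq M$ for some
constant $M>0$.

From here on we use only these properties of $Pz$ and $E$, the equation
$P\wh w=-\wh w$, and the fact that $\wh w$ and $z$ both tend to $+\infty$ at one end
and to $-\infty$ at the other. Replacing $(\wh w,z)$ by $(-\wh w,-z)$ if necessary,
we may assume $b\geq0$. Adding a constant to $z$, we may assume $\wh w>1$ on
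$\Omega=\{z\geq0\}$. For $\lambda>0$ put
\[
v_\lambda=\frac{1-e^{-\lambda z}}{M\lambda^2}.
\]
On $\Omega$ this function is bounded, and
\[
Pv_\lambda=e^{-\lambda z}\Big(\frac{b}{M\lambda}-\frac EM\Big)\geq-1,
\qquad\text{so}\qquad P(\wh w-v_\lambda)\leq1-\wh w<0 .
\]
The function $\wh w-v_\lambda$ tends to $+\infty$ at the end of $\Omega$, so it has
a minimum on $\Omega$. As $P$ has no zeroth order term, the minimum is attained
where $z=0$, and there it is positive. Hence $\wh w>v_\lambda$ on $\Omega$ for every
$\lambda>0$. But $v_\lambda\to\infty$ as $\lambda\to0$ at each point with $z>0$.
This contradiction proves the theorem.
\end{proof}

\section{The proofs of Theorems~\ref{main} and~\ref{aniso}.}\label{sec:proof}

The role of positive mean curvature will be played by the condition
\begin{equation}\label{mc}
F(\nu,A)+F(-\nu,-A)<0\qquad\text{on }\cJ .
\end{equation}
The following lemma adapts the deformation argument of \cite[Section~4]{MMPR1}.

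\begin{lemma}\label{alexlemma}
Let $f_\tau$, $\tau\in[0,1]$, be a smooth family of $F_\tau$-spheres, where each
$F_\tau$ is elliptic and satisfies \eqref{mc}. If $f_0$ is Alexandrov embedded,
then so is $f_1$.
\end{lemma}
\begin{proof}
Fix $r_0>0$ smaller than the focal distances of all the $f_\tau$. Suppose that
$f_\tau$ extends to an immersion of a ball $B$ with $N$ pointing inward, and give
$B$ the induced metric. Let $d(B)$ be the largest $d\leq r_0$ such that the normal
exponential map embeds $\partial B\times[0,d)$ in $B$. We claim that
$d(B)\geq d_0$ for some $d_0>0$ independent of $\tau$ and $B$.

If $d=d(B)<r_0$, the normal geodesics from two distinct boundary points meet at
time $d$. The two corresponding sheets of the open collar are disjoint. So the two
sheets of the parallel surface at distance $d$ touch with opposite normals, and
each normal points to the side on which the other sheet lies. The sum of their shape
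operators at that point is therefore negative semidefinite. If $d(B_n)\to0$ along a
sequence, in the limit we obtain a value of $\tau$ and points of $f_\tau$ with data
$(\nu,A)$ and $(-\nu,A')$, where $A'\leq-A$. Then
\[
0=F_\tau(\nu,A)+F_\tau(-\nu,A')\leq F_\tau(\nu,A)+F_\tau(-\nu,-A)<0,
\]
which proves the claim.

There is $\eta>0$ such that, for $|\tau'-\tau|<\eta$, the sphere $f_{\tau'}$ is a
normal graph over $f_\tau$ of height less than $d_0$. After attaching an outer collar
to $B$, this graph is embedded in the enlarged ball and bounds a ball there. So
Alexandrov embeddedness passes from $f_\tau$ to $f_{\tau'}$, and we reach $\tau=1$ in
finitely many steps.
\end{proof}

\begin{theorem}\label{general}
Let $F$ belong to a balanced class. If $F$ is coercive, there exists an $F$-sphere.
If $F$ is coercive or the class is some $\cB_\Gamma$, then:
\begin{enumerate}[(1)]
\item Every $F$-sphere has $K>0$. In particular, it is unique up to left
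translations and satisfies all the conclusions of Theorem~\ref{pos}.
\item If \eqref{mc} holds, every $F$-sphere is Alexandrov embedded.
\item If $F(-\nu,-A)=-F(\nu,A)$ on $\cJ$, every $F$-sphere is embedded.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume first that $F$ is coercive. Let $F_0=\tr A-2$ if \eqref{mc} holds, and
$F_0=\tr A$ otherwise. The functions $F_\tau=(1-\tau)F_0+\tau F$, $\tau\in[0,1]$,
lie in the same balanced class as $F$. Consider the set of $\tau$ for which there
is an $F_\tau$-sphere with $K>0$. It contains $0$, because a geodesic sphere solves
$F_0=0$. It is open by item~(4) of Theorem~\ref{pos}, and closed by
Lemma~\ref{curv} and Theorem~\ref{compact}. So it contains $1$. This proves
existence, and item~(1) follows from item~(1) of Theorem~\ref{pos}.

Let $f_\tau$ be the Gauss parametrization of the $F_\tau$-sphere, normalized by
$f_\tau(x_0)=1$ for a fixed $x_0\in\esf^2$. By items~(1) and~(4) of
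Theorem~\ref{pos}, this family is smooth. If $F$ satisfies \eqref{mc}, so do all the
$F_\tau$, and Lemma~\ref{alexlemma} gives item~(2).

In the situation of item~(3), all the $F_\tau$ are odd. So $f_\tau$ with the opposite
orientation is again an $F_\tau$-sphere, with Gauss parametrization
$x\mapsto f_\tau(-x)$. By uniqueness, $f_\tau(-x)=q_\tau f_\tau(x)$ for some
$q_\tau\in\esf^3$, and then $q_\tau^2=1$. For the great sphere $f_0$ we have
$q_0=-1$, so $q_\tau=-1$ for all $\tau$ by continuity. At a tangential
self-intersection $f_\tau(x)=f_\tau(y)$, $x\neq y$, we would have $y=-x$, which is
impossible. So all self-intersections are transverse, and they persist under small
changes of $\tau$. The set of $\tau$ for which $f_\tau$ is embedded is thus closed as
well as open. This proves item~(3).

Finally, let $F\in\cB_\Gamma$ be arbitrary and let $S$ be an $F$-sphere. Take a smooth,
odd, non-decreasing, unbounded function $\zeta\colon\R\to\R$ that vanishes on the
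values of $\tr A$ on $S$, and put $\wt F=F+\zeta(\tr A)$. Then $\wt F\in\cB_\Gamma$.
It is coercive, since
\[
\wt F(\nu,\lambda\Pi)\geq F(\nu,0)+\zeta(\lambda),\qquad
\wt F(\nu,-\lambda\Pi)\leq F(\nu,0)-\zeta(\lambda).
\]
It satisfies the hypothesis of item~(2) or~(3) whenever $F$ does. As $S$ is an
$\wt F$-sphere, the coercive case gives $K>0$ on $S$ and items~(2) and~(3). Then
Theorem~\ref{pos} applies to $S$ and the original function $F$.
\end{proof}

\begin{remark}
Existence fails without a balancing condition. For $a\in\R^3-\{0\}$, the function
$F=\tr A-2h-\langle a,\nu\rangle$ is elliptic and coercive. Since $y\mapsto ya$ is a
Killing field of the round metric, $\int(\tr A-2h)\langle a,\nu\rangle\,dS=0$ on
every closed surface. An $F$-sphere would thus have $\langle a,\nu\rangle=0$, and
hence a tangent vector field without zeros.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{aniso}]
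By Section~\ref{sub:aniso}, Theorem~\ref{general} applies to $F=F_{\psi,h}$. If
$\psi$ is even, then $F(\nu,A)+F(-\nu,-A)=-4h$. This gives every assertion except the
value of the index. Each $F_\tau$ in the last proof is of the form
$F_{\psi_\tau,h_\tau}$, with $\psi_\tau=1-\tau+\tau\psi$. So the linearized operators
of the spheres $f_\tau$ represent second variations and form a continuous family of
self-adjoint operators. Their nullity is always three, and therefore their index is
constant. It equals one for the geodesic sphere $f_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Section~\ref{sub:wein}, Theorem~\ref{general} applies to
$F_\varphi\in\cB_{\Gamma_X}$, and gives existence under \eqref{growth}. Existence for
$\varphi(t)=\sqrt{c+t}$ is Theorem~\ref{Ke} below. Items~(\ref{uniq})
and~(\ref{null}) follow from item~(1) of Theorem~\ref{general}, and from
Theorem~\ref{aniso} with $\psi=1$ for the index. Item~(\ref{alex}) holds because
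$F_\varphi(\nu,A)+F_\varphi(-\nu,-A)=-2\varphi(H^2-K_e)$.

By item~(3) of Theorem~\ref{pos}, a $\varphi$-sphere is invariant under the maps
$y\mapsto oq(o^{-1}y)q^{-1}$ with $R_q\in\Gamma_X$. If $X$ does not have constant
curvature, these are all the isometries fixing $o$. If it does, then
$\Gamma_X=\mathrm{SO}(3)$ and the sphere is a geodesic sphere centered at $o$. This
proves item~(\ref{center}).

If $\varphi$ satisfies \eqref{growth}, so does $\varphi+h$. For each $h$ there are then
exactly two Gauss parametrized $(\varphi+h)$-spheres with $o=\pm1$, and they differ by
a sign. By item~(4) of Theorem~\ref{pos} they form a smooth two-sheeted covering of
$\R$, and either sheet is the required family. If $\varphi$ is analytic, then the map
$(u,h)\mapsto F_\varphi[u]-h$ in Step~4 of that theorem is analytic. So the family is
locally given by normal graphs that depend analytically on $h$.
\end{proof}

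\section{Spheres of constant extrinsic curvature.}\label{sec:Ke}

Lemma~\ref{curv} is not available for the equation $K_e=c$. We will instead apply
Theorem~\ref{compact} to parallel surfaces. The argument allows $c$ to depend on the
Gauss map; for the round metric, a sharper result is proved in \cite{GLZ}.

\begin{theorem}\label{Ke}
Let $c\in C^\infty(\esf^2)$ be positive and $\Gamma_X$-invariant. Then $X$ contains
an immersed sphere with $K_e=c(\nu)$ and $H>0$, and it is unique up to left
translations.
\end{theorem}
\begin{proof}
Join the round metric to $g$ by the linear path $g_\tau$, and let
$c_\tau=1-\tau+\tau c$. The functions $F_\tau=H-\sqrt{c_\tau(\nu)+H^2-K_e}$, computed
in $g_\tau$, belong to $\cB_{\Gamma_X}$. A geodesic sphere solves $F_0=0$. By
Theorem~\ref{pos}, it suffices to show that if $f_n$ are $F_{\tau_n}$-spheres with
$K>0$ and $\tau_n\to\tau$, then there is an $F_\tau$-sphere with $K>0$.

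\medskip
{\bf Step 1:} \emph{After left translations and reparametrizations, a subsequence of
$(f_n,N_n)$ converges smoothly to a pair $(f,N)$ such that $f^{-1}N$ is a
diffeomorphism and $df$ never vanishes.}

By \eqref{IIg}, the equation of $f_n$ has the form
\[
\det(A+C_n(\nu))=m_n(\nu),\qquad A+C_n(\nu)>0,
\]
where $C_n\to C$ and $m_n\to m>0$ smoothly. Fix $r\in(0,\pi/2)$ such that
$B_n:=(\cot r)I-C_n\geq I$ for all $n$, and let $B=\lim B_n$. Then
$Z=(A+(\cot r)I)^{-1}$ satisfies $0<Z<B_n^{-1}$. Multiplying the equation by $\det Z$
gives
\begin{equation}\label{Z}
\det B_n\,\det(B_n^{-1}-Z)-m_n\det Z=0 .
\end{equation}
Consider the parallel surface
\[
\wh f_n=f_n\cos r-N_n\sin r=f_ne^{-r\nu_n},\qquad \wh N_n=f_n\sin r+N_n\cos r .
\]
We have $\wh f_n^{\,-1}d\wh f_n=(\sin r)\,e^{rJ}Z^{-1}f_n^{-1}df_n$. So $\wh f_n$ is an
immersion with the same Gauss map $\nu_n$ and the same orientation, and it has
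positive curvature. Differentiating $\wh N_n$, we find that its shape operator on
$\nu^\perp$ is
\[
\wh A=(\cot r)I-(\sin r)^{-2}\,e^{rJ}Ze^{-rJ}.
\]
Thus $Z$ is a decreasing affine function of $\wh A$, and the left side of \eqref{Z}
defines functions $\wh F_n(\nu,\wh A)$ that converge smoothly to some $\wh F$.

On symmetric $2\times2$ matrices the cofactor map is linear and preserves
positivity. Hence, on the compact set $0\leq Z\leq B^{-1}$,
\[
-\partial_Z\wh F=\det B\,\cof(B^{-1}-Z)+m\cof Z\geq\min\{\det B,m\}\cof(B^{-1})>0 .
\]
So Theorem~\ref{compact} applies to $\wh f_n$ for large $n$, with $\cD$ a small
compact neighborhood of this set. A subsequence of $(\wh f_n,\wh N_n)$, and hence of
$(f_n,N_n)$, converges smoothly, and the limit Gauss map is a diffeomorphism. In the
limit, $df$ has the same rank as $Z$. Finally $Z\neq0$, since the left side of
\eqref{Z} equals $1$ at $Z=0$.

\medskip
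{\bf Step 2:} \emph{The set where $df$ has rank one is open.}

This is a case of Labourie's alternative for limits of such surfaces \cite{La}; we
give a direct proof. Let $df$ have rank one at a point. Choose ambient coordinates
$(x,y,z)$ such that, at this point, $N^\perp=\ker dz$ and the image of $df$ is spanned
by $\partial_y$. Nearby, write $N^\perp=\ker\xi$ with $\xi=dz-p\,dx-q\,dy$. The map
$(f,p,q)$ is an immersion, because it determines $f^{-1}N$. As $f^*\xi=0$, we have
$dp\wedge dx+dq\wedge dy=0$ on the surface. So $dq$ vanishes on $\ker df$ at our point,
and $dp$ does not. Hence $(p,y)$ are local coordinates.

The function $v=px-z$ satisfies $dv=x\,dp-q\,dy$. With $k=v_{pp}$ and $V=(1,0,p)$,
\begin{equation}\label{leg}
f=(v_p,\,y,\,pv_p-v),\quad \xi=(-p,v_y,1),\quad f_p=kV,\quad f_{py}=k_yV .
\end{equation}
The same construction applies to $f_n$ for large $n$, on a fixed disk. There
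$k_n\neq0$, so $k$ does not change sign on the disk.

Let $\Theta$ be the symmetric bilinear form obtained by applying $\xi$ to the
Christoffel symbols of the ambient metric. For $f_n$ in the metric $g_{\tau_n}$, and
omitting indices, the coefficients of $|\xi|$ times the second fundamental form are,
up to a common sign,
\[
k+k^2\Theta(V,V),\qquad k\,\Theta(V,f_y),\qquad -v_{yy}+\Theta(f_y,f_y).
\]
Put $\beta=\Theta(V,f_y)$. After division by $k$, the equation $K_e=c$ becomes
\begin{equation}\label{legeq}
v_{yy}-\Theta(f_y,f_y)+Qk=0,\qquad
Q=\frac{\beta^2+c\,|\xi|^2\,|V\wedge f_y|^2}{1+k\,\Theta(V,V)} .
\end{equation}
This equation passes to the limit. Near our point, $Q$ is a smooth function and
$Q>\beta^2$.

Differentiate \eqref{legeq} twice with respect to $p$. By \eqref{leg}, the
$p$-derivatives of $f$ and $f_y$ are linear in $k$ and its derivatives, and
$\xi_{pp}=(0,k_y,0)$. We obtain
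\[
k_{yy}-2\beta k_{py}+Qk_{pp}=O(|k|+|\nabla k|).
\]
Since $k$ vanishes at our point and does not change sign, the strong maximum
principle gives $k=0$ nearby. This proves Step~2.

\medskip
The set where $df$ has rank one is also closed. It is not the whole sphere, since
$\ker df$ would then be a line field without singularities. So it is empty, and $f$
is an $F_\tau$-sphere. It has $K\geq0$ and its Gauss map is a diffeomorphism, so
$K>0$. This completes the proofs of Theorems~\ref{Ke} and~\ref{main}.
\end{proof}

\end{document}
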